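\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={453pt,686pt},centering]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Simply connected manifolds isospectral to\\ non-simply connected ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Whether the Laplace spectrum of a closed Riemannian manifold detects simple connectivity has, to our knowledge, been an open problem. We show that it does not: for every cyclic group, finite or infinite, there is a homogeneous metric on $S^2\times S^3\times S^3$ which is isospectral to a homogeneous space with that fundamental group. The heat trace of a classical compact group can be expressed as the Gram determinant of a scalar product on a space of polynomials. For $\U(2n+1)$ this scalar product is invariant under a group of order two, and the resulting block decomposition shows that $\U(2n+1)$ is equivariantly isospectral to $\SO(2n+2)\times\Sp(n)$. In particular, isospectral compact symmetric spaces need not be locally isometric. We also obtain simply connected isospectral manifolds of different homotopy types in every dimension $d\geq 7$. The smallest such examples previously known to us have dimension $26$.
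\end{abstract}

\section{Introduction and motivation}

This paper is concerned with the topological information contained in the Laplace spectrum of a compact homogeneous space; for earlier work see~\cite{Sutton,AYY} and the literature cited there. The new feature is that we compare quotients of two different Lie groups, rather than two quotients of the same group. Two closed connected Riemannian manifolds are called \emph{isospectral} if the eigenvalue problem
\begin{equation}
 \Delta f = c f
\end{equation}
for the non-negative Laplace operator on functions has the same eigenvalues, with the same multiplicities, on both of them. Isospectral manifolds have the same dimension and the same volume.

It has been known since the work of Vign\'eras~\cite{Vigneras} that isospectral manifolds can have non-isomorphic fundamental groups. These examples, like those obtained by Sunada's method~\cite{Sunada}, have a common Riemannian covering. In that situation, if one of the two manifolds is simply connected, then equality of the volumes forces them to be isometric. Non-isometric simply connected isospectral manifolds were first constructed by Schueth~\cite{Schueth}, as families of metrics on a fixed manifold. Homogeneous examples were found by Sutton~\cite{Sutton}, who used the subgroups with equal dimension data discovered by Larsen and Pink~\cite{LP}. The result closest to ours is the following.

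\begin{Th}[An--Yu--Yu~\cite{AYY}]\label{AYYthm}
Let $n\geq 1$. Embed $\U(2n+1)$ in $\SU(4n+2)$ by $A\mapsto\diag(A,\bar A)$, and embed $\Sp(n)\times\SO(2n+2)$ block diagonally. With the metrics induced by a bi-invariant metric on $\SU(4n+2)$, the two quotient spaces are isospectral. They are simply connected and not homotopy equivalent.
\end{Th}

The smallest pair in Theorem~\ref{AYYthm} has dimension $26$. In all examples of which we are aware, either both manifolds are simply connected or neither is. This leaves open the most basic question about the fundamental group: \emph{is a closed manifold that is isospectral to a simply connected one itself simply connected?} Our main result answers it in the negative.

\begin{Th}\label{main}
For every integer $q\geq 0$ there is a homogeneous Riemannian metric on $S^2\times S^3\times S^3$ which is isospectral to a closed homogeneous Riemannian manifold with fundamental group $\ZZ/q\ZZ$.
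\end{Th}

The case $q=0$ shows that the spectrum does not even detect whether the fundamental group is finite.

\begin{Cor}\label{cor}
In dimension $8$ and in every dimension $d\geq 10$ there is a closed simply connected manifold which is isospectral to a manifold with infinite fundamental group. Moreover, any two finitely generated abelian groups are the fundamental groups of a pair of isospectral closed homogeneous manifolds.
\end{Cor}

All our examples come from one pair of groups. For $n\geq 1$ let
\begin{equation}\label{groups}
 G:=\U(2n+1)\;,\qquad G':=\SO(2n+2)\times\Sp(n)\;,\qquad L:=\U(n)\times\U(1)\;,
\end{equation}
where $\Sp(n)\subset\U(2n)$. We equip $G$ with the bi-invariant metric $-\tr(XY)$, and each factor of $G'$ with the bi-invariant metric $-\frac12\tr(XY)$. The group $L$ is embedded in $G$ and in $G'$ by
\begin{equation}\label{embeddings}
 \iota(A,z):=\diag(A,\bar A,z)\;,\qquad
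 \iota'(A,z):=\bigl(\diag(A_\RR,z_\RR),\,\diag(A,\bar A)\bigr)\;,
\end{equation}
where $A_\RR\in\SO(2n)$ and $z_\RR\in\SO(2)$ are the underlying real matrices. For a closed subgroup $H\subset L$ we write
\begin{equation}
 M_H:=G/\iota(H)\;,\qquad M'_H:=G'/\iota'(H)\;,
\end{equation}
and give these spaces the induced normal homogeneous metrics.

\begin{Th}\label{equiv}
For every $c\in\RR$, the $c$-eigenspaces of the Laplace operators of $G$ and $G'$ are equivalent representations of $L$, acting by right translations. Consequently $M_H$ and $M'_H$ are isospectral for every closed subgroup $H\subset L$.
\end{Th}

Theorem~\ref{main} is obtained by taking for $H$ a circle, and its proof concludes in section~\ref{seccircle}. Other choices of $H$ give two further results. The first concerns symmetric spaces. Gordon and Sutton~\cite{GS} showed that any family of mutually isospectral compact symmetric spaces is finite. It turns out that the members of such a family need not have the same local geometry.

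\begin{Th}\label{symm}
The symmetric space of compact type $\SO(2n+2)\times\Sp(n)$, whose Ricci eigenvalues are $n$ and $n+1$, is isospectral to the symmetric space $\U(2n+1)$, whose Ricci eigenvalues are $0$ and $n+\frac12$.
\end{Th}

The second lowers the dimension in Theorem~\ref{AYYthm} from $26$ to $7$.

\begin{Th}\label{seven}
In every dimension $d\geq 7$ there is a pair of isospectral, closed, simply connected homogeneous manifolds with different second Betti numbers. In dimension $8$ the pair can be chosen to consist of an irreducible left-invariant metric on $\SU(3)$ and a Riemannian product.
\end{Th}

One step of our argument resembles the idea on which Belgun, Cort\'es, Haupt and Lindemann~\cite{BCHL} based their study of left-invariant Einstein metrics on $S^3\times S^3$ (the classification of these metrics has since been completed by Gu and Qi~\cite{GQ}). If a scalar product is invariant under a finite group, then the isotypic components of the group are mutually perpendicular, and an intractable expression in the scalar product breaks into blocks. In~\cite{BCHL} the scalar product is the metric itself. Here the group is $\ZZ_2$, and it preserves a scalar product on a space of polynomials whose Gram determinant is the heat trace of $G$. The two blocks turn out to be the heat traces of the two factors of $G'$.

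The algebraic ingredients have a history of their own. The factorization of Hankel and Toeplitz determinants with an even weight is classical, and it is used in random matrix theory to relate unitary ensembles to orthogonal and symplectic ones~\cite{Rains,Forrester}. A determinant identity of this kind lies behind Theorem~\ref{AYYthm}, where the groups $G$ and $G'$ occur as isotropy groups. Related factorizations are known for characters evaluated at reciprocal variables~\cite{CK} and for Chern--Simons partition functions~\cite{GT}. Determinant formulas for heat traces of classical groups are familiar from two-dimensional Yang--Mills theory~\cite{FMS}. Our contribution is the equivariant identity of Theorem~\ref{equiv}, including the extra circle in $L$, together with its geometric consequences. The proofs use none of the results just quoted.

We close the introduction with a comment on the spaces that occur. For $n=1$ the manifolds $M_L$ and $M'_L$ are an Aloff--Wallach space and the circle bundle $Q^{1,1,1}$ over $S^2\times S^2\times S^2$. Both are well known as internal spaces in Kaluza--Klein theory~\cite{DNP}, although with other metrics. In that context the Laplace spectrum gives the masses of the modes of a scalar field, and Theorems~\ref{main} and~\ref{seven} say that these masses determine neither the fundamental group nor the second Betti number of the internal space.

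\section{Preliminaries}\label{secprel}

Let $K$ be a compact connected Lie group with a bi-invariant metric. We denote by $V_\lambda$ the irreducible representation of highest weight $\lambda$, by $d_\lambda$ its dimension, by $\chi_\lambda$ its character, and by $\rho$ half the sum of the positive roots. By the Peter--Weyl theorem, $L^2(K)=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda$. Right translations $R_k$ act on the second tensor factor, and $\Delta$ acts on the $\lambda$-summand by the scalar $|\lambda+\rho|^2-|\rho|^2$. Writing $E_c(K)$ for the $c$-eigenspace of $\Delta$, we define the \emph{heat character} of $K$ by
\begin{equation}\label{heat}
 \Theta_K(t,k):=\sum_c e^{-tc}\,\tr\bigl(R_k|_{E_c(K)}\bigr)
 =e^{t|\rho|^2}\sum_\lambda d_\lambda\,\chi_\lambda(k)\,e^{-t|\lambda+\rho|^2}\;.
\end{equation}
For $t>0$ the series converges absolutely, and uniformly in $k$. The heat character of a product of groups is the product of the heat characters.

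\begin{Lem}\label{descent}
Let $K$ and $K'$ be compact connected Lie groups with bi-invariant metrics, and let $\iota\colon L\to K$ and $\iota'\colon L\to K'$ be embeddings of a compact connected Lie group. Suppose that
\begin{equation}\label{equalheat}
 \Theta_K(t,\iota(l))=\Theta_{K'}(t,\iota'(l))
\end{equation}
for all $t>0$ and all $l$ in a dense subset of a maximal torus of $L$. Then $E_c(K)\cong E_c(K')$ as $L$-modules for all $c$. Moreover, $K/\iota(H)$ and $K'/\iota'(H)$ are isospectral for every closed subgroup $H\subset L$.
\end{Lem}

\begin{proof}
Both sides of~\eqref{equalheat} are continuous class functions of $l$, so the equation holds on all of $L$. Suppose that the $L$-modules $E_c(K)$ and $E_c(K')$ have different characters for some $c$, and take the smallest such $c$. Multiplying the difference of the two sides of~\eqref{equalheat} by $e^{tc}$ and letting $t\to\infty$, we find that the characters agree, a contradiction.

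The projection $K\to K/\iota(H)$ is a Riemannian submersion with totally geodesic fibres. Pull-back of functions therefore commutes with the Laplace operators, and it identifies the $c$-eigenspace of $K/\iota(H)$ with the space of $H$-invariant vectors in $E_c(K)$. The same holds for $K'$, and equivalent $L$-modules have spaces of $H$-invariants of the same dimension.
\end{proof}

Next we express the heat characters of the three classical groups in~\eqref{groups} as determinants. Fix $n\geq1$. For functions $f,u\colon\ZZ\to\CC$ of at most polynomial growth, define the bilinear forms
\begin{equation}\label{forms}
 b_t(f,u):=\sum_{x\in\ZZ}f(x)u(x)e^{-tx^2}\quad(t>0)\;,\qquad
 b_*(f,u):=\sum_{x=-n}^{n}f(x)u(x)\;.
\end{equation}
For two $r$-tuples $\mathbf f=(f_1,\dots,f_r)$ and $\mathbf u=(u_1,\dots,u_r)$ of such functions we set
\begin{equation}\label{ratio}
 D_t(\mathbf f,\mathbf u):=\frac{\det\bigl(b_t(f_j,u_k)\bigr)_{j,k}}{\det\bigl(b_*(f_j,u_k)\bigr)_{j,k}}\;,
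\end{equation}
provided that the denominator is not zero. An invertible linear substitution in $\mathbf f$ or in $\mathbf u$ multiplies numerator and denominator by the same factor, so it does not change $D_t$.

For $x=(x_1,\dots,x_r)\in\ZZ^r$ we abbreviate $\mathbf f[x]:=\det(f_j(x_i))_{i,j}$. If $X\subset\ZZ$ and $w$ is a function on $X$ which is finitely supported or rapidly decreasing, the Cauchy--Binet formula reads
\begin{equation}\label{CB}
 \det\Bigl(\sum_{x\in X}f_j(x)u_k(x)w(x)\Bigr)_{j,k}
 =\sum_{\substack{x_1>\dots>x_r\\ x_i\in X}}\mathbf f[x]\,\mathbf u[x]\,w(x_1)\cdots w(x_r)\;.
\end{equation}
We shall use the tuples of monomials
\begin{equation}
 \mathbf p:=(1,x,\dots,x^{2n})\;,\qquad
 \mathbf p^+:=(1,x^2,\dots,x^{2n})\;,\qquad
 \mathbf p^-:=(x,x^3,\dots,x^{2n-1})\;,
\end{equation}
of lengths $2n+1$, $n+1$ and $n$, and the number $s:=1^2+2^2+\dots+n^2$.

\begin{Prop}\label{dets}
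With the metrics fixed in the introduction, the following formulas hold.
\begin{enumerate}
\item[(a)] If $k\in\U(2n+1)$ has pairwise distinct eigenvalues $e^{i\alpha_1},\dots,e^{i\alpha_{2n+1}}$, then
\[
 \Theta_{\U(2n+1)}(t,k)=e^{2st}\,D_t\bigl(\mathbf p,(e^{i\alpha_1x},\dots,e^{i\alpha_{2n+1}x})\bigr)\;.
\]
\item[(b)] If $k\in\SO(2n+2)$ has rotation angles $\beta_1,\dots,\beta_{n+1}$ with pairwise distinct cosines, then
\[
 \Theta_{\SO(2n+2)}(t,k)=e^{st}\,D_t\bigl(\mathbf p^+,(\cos\beta_1x,\dots,\cos\beta_{n+1}x)\bigr)\;.
\]
\item[(c)] If $k\in\Sp(n)$ has $2n$ pairwise distinct eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_n}$, then
\[
 \Theta_{\Sp(n)}(t,k)=e^{st}\,D_t\bigl(\mathbf p^-,(\sin\theta_1x,\dots,\sin\theta_nx)\bigr)\;.
\]
\end{enumerate}
\end{Prop}

\begin{proof}
In each case the metric is normalized so that the angles are orthonormal coordinates on the Lie algebra of the standard maximal torus. Weights are therefore integer vectors, and their norm is the Euclidean one. We label representations by $x=\lambda+\rho$, and we write $\mathbf u$ for the second argument of $D_t$. The hypotheses on $k$ say that the Weyl denominator, which is a non-zero multiple of $\mathbf u[\rho]$, does not vanish.

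(a) Here $\rho=(n,n-1,\dots,-n)$ and $|\rho|^2=2s$, and $x$ runs through the strictly decreasing vectors in $\ZZ^{2n+1}$. Weyl's dimension and character formulas give
\begin{equation}
 d_\lambda=\prod_{i<j}\frac{x_i-x_j}{\rho_i-\rho_j}=\frac{\mathbf p[x]}{\mathbf p[\rho]}\;,\qquad
 \chi_\lambda(k)=\frac{\mathbf u[x]}{\mathbf u[\rho]}\;.
\end{equation}
By~\eqref{CB}, the numerator of $D_t(\mathbf p,\mathbf u)$ is $\sum_x\mathbf p[x]\,\mathbf u[x]\,e^{-t|x|^2}$. The denominator is the single term $\mathbf p[\rho]\,\mathbf u[\rho]$, because $\rho$ is the only strictly decreasing $(2n+1)$-tuple in $\{-n,\dots,n\}$. Comparison with~\eqref{heat} proves the formula.

(b) Here $\rho=(n,\dots,1,0)$ and $|\rho|^2=s$, and $x$ runs through the integer vectors with $x_1>\dots>x_n>|x_{n+1}|$. The dimension formula is
\begin{equation}
 d_\lambda=\prod_{i<j}\frac{x_i^2-x_j^2}{\rho_i^2-\rho_j^2}=\frac{\mathbf p^+[x]}{\mathbf p^+[\rho]}\;,
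\end{equation}
and the character formula is
\begin{equation}\label{charD}
 \chi_\lambda(k)=\frac{\det(2\cos x_j\beta_m)_{j,m}+\det(2i\sin x_j\beta_m)_{j,m}}{\det(2\cos\rho_j\beta_m)_{j,m}}\;.
\end{equation}
Put $\varepsilon(0):=1$ and $\varepsilon(y):=2$ for $y>0$. A change of the sign of $x_{n+1}$ preserves $d_\lambda$ and $|x|$. It reverses the sign of the sine determinant in~\eqref{charD}, which vanishes if $x_{n+1}=0$. Hence
\begin{equation}\label{sumD}
 e^{-st}\,\Theta_{\SO(2n+2)}(t,k)=\sum_{x_1>\dots>x_{n+1}\geq0}\varepsilon(x_{n+1})\,
 \frac{\mathbf p^+[x]\,\mathbf u[x]}{\mathbf p^+[\rho]\,\mathbf u[\rho]}\,e^{-t|x|^2}\;.
\end{equation}
On the other hand, all entries of $\mathbf p^+$ and $\mathbf u$ are even functions. So the sums~\eqref{forms} can be written as sums over $x\geq0$ with the additional weight $\varepsilon(x)$. By~\eqref{CB}, the numerator of $D_t(\mathbf p^+,\mathbf u)$ is then
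\[
 2^n\sum_{x_1>\dots>x_{n+1}\geq0}\varepsilon(x_{n+1})\,\mathbf p^+[x]\,\mathbf u[x]\,e^{-t|x|^2}\;,
\]
and the denominator is $2^n\,\mathbf p^+[\rho]\,\mathbf u[\rho]$. Their quotient is~\eqref{sumD}.

(c) Here $\rho=(n,\dots,1)$ and $|\rho|^2=s$, and $x$ runs through the integer vectors with $x_1>\dots>x_n>0$. Weyl's formulas give
\begin{equation}
 d_\lambda=\prod_i\frac{x_i}{\rho_i}\prod_{i<j}\frac{x_i^2-x_j^2}{\rho_i^2-\rho_j^2}=\frac{\mathbf p^-[x]}{\mathbf p^-[\rho]}\;,\qquad
 \chi_\lambda(k)=\frac{\mathbf u[x]}{\mathbf u[\rho]}\;.
\end{equation}
All entries of $\mathbf p^-$ and $\mathbf u$ are odd functions, so each sum in~\eqref{forms} is twice the corresponding sum over $x>0$. We conclude as in (a), since the factor $2^n$ cancels in~\eqref{ratio}.
\end{proof}

\begin{remark}
The same computation with $\mathbf u=\mathbf p$ gives $\Theta_G(t,e)=e^{2st}D_t(\mathbf p,\mathbf p)$. Thus the ordinary heat trace of $G$ is, up to an elementary factor, the Gram determinant of the scalar product $b_t$ on the space of real polynomials of degree at most $2n$.
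\end{remark}

\section{Heat characters invariant under a group of order two}

The forms $b_t$ and $b_*$ are invariant under the group $\Gamma\cong\ZZ_2$ generated by the involution $(\sigma f)(x):=f(-x)$. The isotypic components of $\Gamma$ are the even and the odd functions, and these are therefore perpendicular for both forms. The polynomials of degree at most $2n$ form a $\Gamma$-module, whose components have the bases $\mathbf p^+$ and $\mathbf p^-$. The span of the exponentials in Proposition~\ref{dets}(a) is in general not a $\Gamma$-module. For elements of $\iota(L)$, however, it contains a large enough space of odd functions.

\begin{Prop}\label{split}
Let $l=\bigl(\diag(e^{i\theta_1},\dots,e^{i\theta_n}),e^{i\varphi}\bigr)\in L$. Assume that $\cos\theta_1,\dots,\cos\theta_n,\cos\varphi$ are pairwise distinct and that $\sin\theta_j\neq0$ for all $j$. Then $\Theta_G(t,\iota(l))=\Theta_{G'}(t,\iota'(l))$ for all $t>0$.
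\end{Prop}

\begin{proof}
The eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_n},e^{i\varphi}$ of $\iota(l)$ are pairwise distinct, so Proposition~\ref{dets}(a) applies. We reorder $\mathbf p$ as $(\mathbf p^+,\mathbf p^-)$, and we replace each pair $e^{\pm i\theta_jx}$ by $\cos\theta_jx$ and $\sin\theta_jx$. This gives
\begin{equation}\label{step1}
 \Theta_G(t,\iota(l))=e^{2st}\,D_t\bigl((\mathbf p^+,\mathbf p^-),(\mathbf v,\mathbf u^-)\bigr)\;,
\end{equation}
where
\[
 \mathbf v:=(\cos\theta_1x,\dots,\cos\theta_nx,e^{i\varphi x})\;,\qquad
 \mathbf u^-:=(\sin\theta_1x,\dots,\sin\theta_nx)\;.
\]
Let $\mathbf u^+:=(\cos\theta_1x,\dots,\cos\theta_nx,\cos\varphi x)$ be the even part of $\mathbf v$. Let $b$ denote either $b_t$ or $b_*$, and write $b(\mathbf f,\mathbf u)$ for the matrix with entries $b(f_j,u_k)$. Since even and odd functions are perpendicular, we have $b(\mathbf p^+,\mathbf u^-)=0$ and $b(\mathbf p^+,\mathbf v)=b(\mathbf p^+,\mathbf u^+)$. The two matrices which enter~\eqref{step1} thus have the form
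\begin{equation}
 \begin{pmatrix} b(\mathbf p^+,\mathbf u^+) & 0\\[2pt] b(\mathbf p^-,\mathbf v) & b(\mathbf p^-,\mathbf u^-)\end{pmatrix}\;,
\end{equation}
with square diagonal blocks of sizes $n+1$ and $n$. Taking determinants, we obtain
\begin{equation}\label{step2}
 \Theta_G(t,\iota(l))=e^{st}D_t(\mathbf p^+,\mathbf u^+)\cdot e^{st}D_t(\mathbf p^-,\mathbf u^-)\;.
\end{equation}
By~\eqref{embeddings}, the first component of $\iota'(l)$ has the rotation angles $\theta_1,\dots,\theta_n,\varphi$, and the second has the eigenvalues $e^{\pm i\theta_j}$. By Proposition~\ref{dets}(b) and (c), the right-hand side of~\eqref{step2} is the product of the heat characters of these two components. This product is $\Theta_{G'}(t,\iota'(l))$.
\end{proof}

The elements $l$ admitted in Proposition~\ref{split} are dense in a maximal torus of $L$. Together with Lemma~\ref{descent}, this proves Theorem~\ref{equiv}.

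It remains to determine the topology of the quotients. We identify $\pi_1(L)$ with $\ZZ^2$ by means of the winding numbers $(p,q)$ of $\det A$ and $z$. Recall that $\pi_1(G)=\ZZ$ and $\pi_1(G')=\ZZ_2$.

\begin{Prop}\label{homotopy}
The embeddings $\iota$ and $\iota'$ induce on fundamental groups the maps
\begin{equation}
 \iota_*(p,q)=q\in\ZZ\;,\qquad \iota'_*(p,q)=p+q \bmod 2\;.
\end{equation}
If $H\subset L$ is closed and connected, then $\pi_1(M_H)$ and $\pi_2(M_H)$ are the cokernel and the kernel of the composition $\pi_1(H)\to\pi_1(L)\to\pi_1(G)$. The analogous statement holds for $M'_H$.
\end{Prop}

\begin{proof}
The determinant identifies $\pi_1(G)$ with $\ZZ$, and $\det\iota(A,z)=z$. The group $\Sp(n)$ is simply connected, and a full rotation in one coordinate plane generates $\pi_1(\SO(2n+2))$. This gives the two formulas. The last assertion follows from the exact homotopy sequence of $G\to M_H$, since $\pi_2$ of a compact Lie group vanishes.
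\end{proof}

We now go through three choices of $H$, in order of increasing dimension.

\subsection{The case $H=\{e\}$}

Here Theorem~\ref{equiv} states that $G$ and $G'$ are isospectral. The Ricci tensor of a bi-invariant metric is $-\frac14B$, where $B$ is the Killing form. We have $B(X,Y)=2n\tr(XY)$ on $\mathfrak{so}(2n+2)$ and $B(X,Y)=(2n+2)\tr(XY)$ on $\mathfrak{sp}(n)$. So the Ricci eigenvalues of $G'$ are $n$ and $n+1$. On $\mathfrak u(2n+1)$ the Killing form vanishes on the centre and equals $(4n+2)\tr(XY)$ on $\mathfrak{su}(2n+1)$. So the Ricci eigenvalues of $G$ are $0$ and $n+\frac12$. This proves Theorem~\ref{symm}.

As an illustration, the following table lists the first eigenvalues for $n=1$. Each multiplicity is written as the sum of the numbers $d_\lambda^2$ which contribute to it.
\begin{center}\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c}
 eigenvalue & $\U(3)$ & $\SO(4)\times\Sp(1)$ & multiplicity\\ \hline
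 $0$ & $1$ & $1$ & $1$\\
 $3$ & $1+9+9+1$ & $16+4$ & $20$\\
 $4$ & $9+9$ & $9+9$ & $18$\\
 $6$ & $64$ & $16\cdot4$ & $64$\\
 $7$ & $36+36$ & $9\cdot4+9\cdot4$ & $72$\\
 $8$ & $9+36+36+9$ & $81+9$ & $90$
\end{tabular}
\end{center}

\subsection{The case $H\cong\U(1)$}\label{seccircle}

From now on $n=1$, so that $L$ is a two-dimensional torus and $\dim G=\dim G'=9$. For $q\geq0$ consider the circle
\begin{equation}
 H_q:=\{(z^{q+1},z^q)\mid z\in\U(1)\}\subset L\;.
\end{equation}
The parametrization is injective, because $q$ and $q+1$ are coprime. Hence $\pi_1(H_q)$ is generated by $(q+1,q)$, and Proposition~\ref{homotopy} yields
\begin{equation}
 \pi_1(M_{H_q})=\ZZ/q\ZZ\;,\qquad \pi_1(M'_{H_q})=0\;.
\end{equation}
These two eight-dimensional homogeneous spaces are isospectral by Theorem~\ref{equiv}.

To identify $M'_{H_q}$, we regard $S^3=\Sp(1)$ as the group of unit quaternions. The double covering $S^3\times S^3\to\SO(4)$ sends $(a,b)$ to the map $y\mapsto ayb^{-1}$. In particular, $(e^{i\alpha},e^{i\beta})$ rotates the plane spanned by $1,i$ through the angle $\alpha-\beta$, and the plane spanned by $j,k$ through the angle $\alpha+\beta$. Under the resulting double covering $S^3\times S^3\times S^3\to G'$, the circle
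\begin{equation}
 C_q:=\bigl\{\bigl(e^{i(2q+1)\tau},\,e^{-i\tau},\,e^{i(2q+2)\tau}\bigr)\bigm|\tau\in\RR\bigr\}
\end{equation}
is therefore mapped onto $\iota'(H_q)$. It contains the non-trivial element $(-1,-1,1)$ of the kernel, at $\tau=\pi$. So $C_q$ is the full preimage of $\iota'(H_q)$, and
\begin{equation}
 M'_{H_q}=(S^3\times S^3\times S^3)/C_q\;.
\end{equation}
Since $C_q$ projects injectively to the second factor, the first and third factors act freely on this quotient by left translations, with orbit space $S^3/\U(1)=S^2$. Thus $M'_{H_q}$ is a principal $(S^3\times S^3)$-bundle over $S^2$. Such a bundle is trivial, because its structure group is simply connected. Hence $M'_{H_q}$ is diffeomorphic to $S^2\times S^3\times S^3$, and the proof of Theorem~\ref{main} is complete.

\begin{proof}[Proof of Corollary~\ref{cor}]
The spectrum of a Riemannian product is determined by the spectra of its factors. For the first assertion, take the pair $M_{H_0}$, $M'_{H_0}$ and, if $d\geq10$, multiply both manifolds by a round sphere $S^{d-8}$. For the second, write the two groups as $\prod_i\ZZ/q_i\ZZ$ and $\prod_j\ZZ/r_j\ZZ$. The manifolds
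\[
 \prod_iM_{H_{q_i}}\times\prod_jM'_{H_{r_j}}\qquad\text{and}\qquad
 \prod_iM'_{H_{q_i}}\times\prod_jM_{H_{r_j}}
\]
are isospectral and have the required fundamental groups.
\end{proof}

Another circle of interest is $H=\{1\}\times\U(1)$, whose fundamental group is generated by $(0,1)$. By Proposition~\ref{homotopy}, both quotients are simply connected, with $\pi_2(M_H)=0$ and $\pi_2(M'_H)\cong\ZZ$. By the Hurewicz theorem their second Betti numbers are $0$ and $1$. The space $M'_H$ is the Riemannian product of $\SO(4)/\SO(2)$ and $\Sp(1)$. The group $\SU(3)$ acts simply transitively on $M_H$, so $M_H$ is $\SU(3)$ with a left-invariant metric.

This metric is irreducible. Indeed, suppose that $M_H=N_1\times N_2$ is a Riemannian product of manifolds of positive dimension. Both factors are compact and simply connected, so by de Rham's theorem the connected group $\SU(3)$ preserves the decomposition. The stabilizer of a point of $N_1$ then acts simply transitively on $N_2$, and vice versa. So $N_1$ and $N_2$ are diffeomorphic to non-trivial compact simply connected Lie groups, and $\pi_3(M_H)$ has rank at least two. This contradicts $\pi_3(\SU(3))=\ZZ$. We have proved Theorem~\ref{seven} for $d=8$.

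\subsection{The case $H=L$}

We keep $n=1$. The group $\SU(3)$ acts transitively on $M_L$, and the covering of $G'$ used above gives a description of $M'_L$:
\begin{equation}
 M_L=\SU(3)/\{\diag(z,\bar z,1)\}\;,\qquad
 M'_L=(S^3\times S^3\times S^3)/\{(z,w,z\bar w)\}\;,
\end{equation}
where $z,w\in\U(1)$. These are the two seven-dimensional spaces mentioned in the introduction, and they are isospectral by Theorem~\ref{equiv}. The maps $\iota_*$ and $\iota'_*$ of Proposition~\ref{homotopy} are surjective, with kernels of rank one and two. Hence both spaces are simply connected, and
\begin{equation}
 b_2(M_L)=1\;,\qquad b_2(M'_L)=2\;.
\end{equation}
This proves Theorem~\ref{seven} for $d=7$. For $d\geq9$ we multiply both spaces by a round sphere $S^{d-7}$, which changes the two Betti numbers by the same amount. The proof of Theorem~\ref{seven} is complete.

\begin{remark}
Our construction does not decide whether the spectrum detects simple connectivity in dimensions $4$ to $7$ or in dimension $9$. Nor does it decide whether the spectrum of a closed manifold detects the Einstein condition, although Theorem~\ref{symm} comes close. The ratio of the two Ricci eigenvalues of $G'$ tends to $1$ as $n\to\infty$, whereas the isospectral manifold $G$ has infinite fundamental group and, by Myers' theorem, admits no metric of positive Ricci curvature. The ratio itself cannot be adjusted in our argument, because the relative scale of the two factors of $G'$ is fixed by the requirement that both blocks in~\eqref{step2} come from the same form $b_t$.
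\end{remark}

\end{document}
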